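# A short proof that the Gromoll–Meyer sphere admits positive sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof that the Gromoll–Meyer exotic 7-sphere admits a metric of positive sectional curvature. The only curvature formulas used are O'Neill's formula, the warped product formula and the Gauss equation. No gluing theorem and no analysis of zero-curvature planes is needed. The same proof covers every homotopy 7-sphere.

## 1. Introduction

Let $G=S^3$ be the group of unit quaternions. The Gromoll–Meyer sphere $\Sigma_{GM}$ is the quotient of $Sp(2)$ by the free action
$$q\star\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}qa\bar q&qb\\qc\bar q&qd\end{pmatrix},\qquad q\in G .$$
It is homeomorphic but not diffeomorphic to $S^7$ [GM].

**Theorem A.** *$\Sigma_{GM}$ admits a smooth Riemannian metric of positive sectional curvature.*

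### Previous results

Gromoll and Meyer [GM] constructed a metric of nonnegative curvature on $\Sigma_{GM}$. Wilhelm [W] and Eschenburg–Kerin [EK] obtained positive curvature almost everywhere. Petersen and Wilhelm [PW] announced Theorem A in 2008, using six successive deformations. A gap in their argument has been reported (see [SG]).

Three further proofs appeared as preprints in September 2026.

- Ouyang [Ou] deforms the bi-invariant metric of $Sp(2)$. He controls the curvature to third order through an algebraic analysis of the horizontal commuting planes.
- Guo, Fang and Lu [GFL] make a two-stage perturbation of a Cheeger deformation of the Eschenburg–Kerin metric.
- He, Liu and Yau [HLY] treat all homotopy 7-spheres by gluing two positively curved disks. On one disk they compute and estimate the full curvature tensor of a connection metric with variable fibre radius. On the other they construct a doubly warped metric. They then match the boundary metrics, compare second fundamental forms, and apply the Reiser–Wraith gluing theorem.

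The two-disk method has since been applied in other dimensions [DHZ, GG] and to strongly positive curvature [LLY].

### What is new

The contribution of this paper is the proof. We keep the geometric picture of [HLY]: a principal bundle over a sphere, a connection that is flat outside a round cap, and short fibres whose radius is slightly concave over that cap. Two elementary lemmas replace the curvature tensor estimates, the two disk metrics, the boundary matching and the gluing theorem.

- **Lemma 1** shows that a closed $S^3$-manifold admits positive curvature if some invariant metric and invariant function satisfy one inequality. The inequality involves only planes containing a vector orthogonal to the orbits, and the metric need not be nonnegatively curved.
- **Lemma 2** shows that any given positive multiple of the height function satisfies this inequality on a suitable egg-shaped hypersurface.

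The part of the bundle where the connection is not flat is then handled by compactness. Unlike [Ou] and [GFL], we do not obtain metrics close to a prescribed nonnegatively curved one.

### The statement proved

Let $G$ act orthogonally on $\mathbb R^n$, $n\ge2$. It then acts on the unit sphere $S^n\subset\mathbb R^n\times\mathbb R$ by $q(x,z)=(qx,z)$. A *star bundle* (cf. [DPR, S]) is a principal right $G$-bundle $\pi:P\to S^n$ with a free left $G$-action $\star$ such that
$$q\star(ph)=(q\star p)h,\qquad \pi(q\star p)=q\,\pi(p).$$
The principal action descends to the closed manifold $\Sigma=P/\star$.

**Theorem B.** *For every star bundle, $\Sigma$ admits a smooth $G$-invariant metric of positive sectional curvature.*

Theorem A is the case $P=Sp(2)$. The principal action is right multiplication by $\operatorname{diag}(1,h)$, the map $\pi$ takes the first column $(a,c)$, and
$$x=(\operatorname{Im}a,\,c)\in\mathbb R^7,\qquad z=\operatorname{Re}a .$$
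Here $G$ acts on $x$ by conjugation.

## 2. Notation and standard facts

Write $K(X,Y)=\langle R(X,Y)Y,X\rangle$ for the unnormalized sectional curvature. Give $G$ its round metric $g_G$ of curvature $1$, and let $\mathfrak g=T_1G=\operatorname{Im}\mathbb H$.

If $G$ acts isometrically on $M$, with action fields $\xi^*$ for $\xi\in\mathfrak g$, define $\mu=\mu_M:TM\to\mathfrak g$ by
$$\langle\mu X,\xi\rangle=\langle X,\xi^*\rangle .$$
Thus $\mu X=0$ means that $X$ is orthogonal to the orbit. Converting a right action into a left action by inversion only changes the sign of $\mu$.

We use three standard facts.

**(F1) Riemannian submersions** [ON; Be, Ch. 9]. For horizontal fields $X,Y$ projecting to $\bar X,\bar Y$,
$$K(\bar X,\bar Y)=K(X,Y)+\tfrac34\big|[X,Y]^{\rm vert}\big|^2\ \ge\ K(X,Y).$$
A geodesic with horizontal initial velocity projects to a geodesic.

**(F2) Warped products** [BO, §7]. Let $r>0$ be a smooth function on $(M,g)$. The metric $g+r^2g_G$ on $M\times G$ satisfies
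$$
\begin{aligned}
K\big((X,U),(Y,V)\big)={}&K_M(X,Y)+r^2(1-|\nabla r|^2)\,|U\wedge V|^2\\
&-r\Big(\nabla^2r(X,X)|V|^2-2\nabla^2r(X,Y)\langle U,V\rangle+\nabla^2r(Y,Y)|U|^2\Big),
\end{aligned}
$$
where $U,V$ are measured with $g_G$.

**(F3) Compactness.** Let $\varphi,\psi$ be continuous functions on a compact space, with $\psi\ge0$ everywhere and $\varphi>0$ wherever $\psi=0$. Then $\varphi+C\psi>0$ for all large $C$. Indeed, on the compact set $\{\varphi\le0\}$ the function $\psi$ is bounded away from zero.

## 3. A criterion for positive curvature

Let $M$ be a closed $G$-manifold with an invariant metric $g$ and a smooth invariant function $u$. For $X,Y\in T_pM$ with $\mu X=0$, put
$$E(X,Y)=K(X,Y)+\nabla^2u(X,X)\,|\mu Y|^2 .$$
Call $(g,u)$ **admissible** if $E(X,Y)>0$ for all linearly independent $X,Y$ with $\mu X=0$.

The quantity $E$ is homogeneous of degree two in each argument, and is unchanged when a multiple of $X$ is added to $Y$. It therefore suffices to test orthonormal pairs.

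**Lemma 1.** *If $M$ has an admissible pair $(g,u)$, then $M$ has a smooth $G$-invariant metric of positive sectional curvature.*

The proof is Cheeger's deformation [C] with a parameter that depends on the point. For $u=0$ it reduces to a known property of long Cheeger deformations by $S^3$, which is also exploited in [PW].

*Proof.* We may assume that $G$ acts on the left. For small $\varepsilon>0$ the function
$$r=\varepsilon-\varepsilon^3u$$
is positive. Give $M\times G$ the metric $g+r^2g_G$. The action $q(p,h)=(qp,qh)$ is free and isometric, and the map $(p,h)\mapsto h^{-1}p$ identifies its quotient with $M$. Let $g_\varepsilon$ be the quotient metric. It is $G$-invariant, because the isometries $(p,h)\mapsto(p,hk^{-1})$ induce the given action on $M$.

Every orbit contains a point $(p,1)$. The vertical vectors there are $(\xi^*,\xi)$, so the horizontal vectors are
$$\hat X=(X,\,-r^{-2}\mu X),\qquad X\in T_pM. \tag{1}$$
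By (F1), it suffices to show that $K(\hat X,\hat Y)>0$ for all $g$-orthonormal $X,Y$. By (F2),
$$K(\hat X,\hat Y)=K_M(X,Y)+\frac{\varepsilon^3}{r^3}\,H+\frac{1-|\nabla r|^2}{r^6}\,W, \tag{2}$$
where
$$
\begin{aligned}
H&=\nabla^2u(X,X)|\mu Y|^2-2\nabla^2u(X,Y)\langle\mu X,\mu Y\rangle+\nabla^2u(Y,Y)|\mu X|^2,\\
W&=|\mu X\wedge\mu Y|^2 .
\end{aligned}
$$
Note that $H$ is a quadratic form in $X\otimes\mu Y-Y\otimes\mu X$, which is alternating in $X,Y$. Hence $K_M$, $H$ and $W$ depend only on the plane spanned by the orthonormal pair. They are continuous functions on the compact Grassmann bundle of 2-planes of $M$, and they do not depend on $\varepsilon$.

If $W=0$ on a plane, that plane has an orthonormal basis $X,Y$ with $\mu X=0$. On such a plane $K_M+H=E(X,Y)>0$. By (F3) and compactness, there are constants $C,\kappa>0$ such that
$$K_M+H+CW\ge\kappa\quad\text{on all planes.}$$
As $\varepsilon\to0$, the coefficient of $H$ in (2) tends uniformly to $1$, and the coefficient of $W$ tends uniformly to $+\infty$. Since $H$ is bounded and $W\ge0$, expression (2) is at least $\kappa/2$ on all planes once $\varepsilon$ is small. ∎

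## 4. An admissible pair on the standard sphere

**Lemma 2.** *For every $A>0$ there is an admissible pair $(g_B,u)$ on $S^n$ such that, on the southern hemisphere $\{z\le0\}$, the metric $g_B$ is the unit round metric and $u=Az$.*

*Proof.* Choose $L>0$ with $|\xi^*(x)|\le L|\xi||x|$ for all $\xi\in\mathfrak g$ and $x\in\mathbb R^n$. Choose a smooth function $f:\mathbb R\to\mathbb R$ with
$$f(z)=z^2\ \text{ for } z\le0,\qquad f''>0,\qquad f'\le\frac1{AL^2}.$$
To obtain $f$, take for $f''$ a positive smooth function that equals $2$ on $(-\infty,0]$ and has integral at most $1/(AL^2)$ over $[0,\infty)$. Then integrate twice, with $f(0)=f'(0)=0$.

The function $F(x,z)=|x|^2+f(z)$ is proper and $G$-invariant. It has positive definite Hessian and attains its minimum $0$ at the origin. Hence every ray from the origin meets the hypersurface
$$B=\{(x,z):\ |x|^2+f(z)=1\}$$
exactly once, and transversally. Radial projection is therefore an equivariant diffeomorphism $B\to S^n$, and it is the identity where $z\le0$. So it suffices to show that the induced metric on $B$ and the function $u=Az|_B$ form an admissible pair.

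Put $m=|\operatorname{grad}F|$, and write tangent vectors as $Y=(Y_x,Y_z)\in\mathbb R^n\times\mathbb R$. The second fundamental form of $B$ is positive definite:
$$\mathrm{II}(Y,Y)=\frac{2|Y_x|^2+f''\,Y_z^2}{m}.$$
A geodesic of $B$ with velocity $X$ has Euclidean acceleration $-\mathrm{II}(X,X)\operatorname{grad}F/m$. Taking its $z$-component gives
$$\nabla^2u(X,X)=-\frac{Af'}{m}\,\mathrm{II}(X,X).$$
Since $|x|\le1$ on $B$, we have $|\mu Y|\le L|Y_x|$. Hence $Af'|\mu Y|^2\le|Y_x|^2$.

Now let $X,Y$ be linearly independent with $\mu X=0$. After adding a multiple of $X$ to $Y$, we may assume $\mathrm{II}(X,Y)=0$. The Gauss equation then gives $K(X,Y)=\mathrm{II}(X,X)\,\mathrm{II}(Y,Y)$, so
$$
\begin{aligned}
E(X,Y)&=\frac{\mathrm{II}(X,X)}{m}\Big(2|Y_x|^2+f''Y_z^2-Af'|\mu Y|^2\Big)\\
&\ge\frac{\mathrm{II}(X,X)}{m}\Big(|Y_x|^2+f''Y_z^2\Big)>0 .\qquad∎
\end{aligned}
$$

## 5. Proof of Theorem B

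By Lemma 1, it suffices to find an admissible pair on $\Sigma$. Let $D\subset S^n$ be the closed cap $\{z\le-\tfrac12\}$.

### Step 1. A connection that is flat outside $D$

Averaging any principal connection over the star action gives a $\star$-invariant connection form $\omega_1$ on $P$.

The north pole $o=(0,1)$ is fixed by $G$. For $p_0\in\pi^{-1}(o)$, the equation $q\star p_0=p_0\,\alpha(q)$ defines a homomorphism $\alpha:G\to G$. It is injective because $\star$ is free, so it is an automorphism of $S^3$ and hence inner. Moving $p_0$ in its fibre conjugates $\alpha$, so we may assume
$$q\star p_0=p_0\,q .$$
For $Sp(2)$, one takes $p_0$ to be the identity matrix.

Transport $p_0$ by $\omega_1$ along the meridians from $o$. This gives a smooth section $s$ over $S^n\setminus\{-o\}$. Since $\omega_1$ is $\star$-invariant, $q\star s(y)=s(qy)\,q$. In the trivialization $(y,h)\mapsto s(y)h$, the star action is therefore
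$$q\star(y,h)=(qy,qh). \tag{3}$$
In particular, the product connection $\omega_0=h^{-1}dh$ is $\star$-invariant.

Choose a smooth function $\chi(z)$ that vanishes near $z=-1$ and equals $1$ for $z\ge-\frac12$. Then
$$\omega=\chi\,\omega_0+(1-\chi)\,\omega_1$$
is a smooth $\star$-invariant connection on all of $P$. It equals $\omega_0$ over $S^n\setminus D$.

### Step 2. The metric

Let $t>0$, and let $g_B$ be any invariant metric on $S^n$ that is the unit round metric on the southern hemisphere. Put
$$g_P=\pi^*g_B+t^2|\omega|^2 .$$
Both actions on $P$ are isometric, and $\pi$ is a Riemannian submersion. For the principal action, $\mu_P=t^2\omega$.

Over a neighbourhood of $D$, the metric $g_P$ does not depend on the choice of $g_B$. We can therefore fix two constants before choosing $g_B$.

*The constant $t$.* Consider orthonormal pairs $X,Y$ over $D$ with $\omega(X)=\omega(Y)=0$. They form a compact set independent of $t$. For these pairs, (F1) gives
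$$K_P(X,Y)=1-\tfrac34t^2|d\omega(X,Y)|^2 .$$
Fix $t$ so small that this is always positive.

*The constant $A$.* Now consider the compact set of orthonormal pairs $X,Y$ over $D$ with $\mu_PX=0$. By the choice of $t$, we have $K_P(X,Y)>0$ wherever $\mu_PY=0$. By (F3), there is $A>0$ such that
$$K_P(X,Y)+\tfrac A2\,|\mu_PY|^2>0\quad\text{for all these pairs.} \tag{4}$$

Finally, take $(g_B,u)$ from Lemma 2 for this $A$. Let $g_\Sigma$ be the quotient of $g_P$ by the star action. The function $u\circ\pi$ is invariant under both actions, so it descends to an invariant function $\bar u$ on $\Sigma$.

### Step 3. The pair $(g_\Sigma,\bar u)$ is admissible

Let $\bar X,\bar Y$ be an orthonormal pair on $\Sigma$ with $\mu_\Sigma\bar X=0$. Lift it to an orthonormal pair $X,Y\in T_pP$ orthogonal to the star orbit. Put $X_0=\pi_*X$ and $Y_0=\pi_*Y$.

The principal action fields on $P$ project to the action fields on $\Sigma$. Therefore
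$$\mu_PX=\mu_\Sigma\bar X=0,\qquad \mu_PY=\mu_\Sigma\bar Y .$$
So $X$ is horizontal for both submersions $P\to\Sigma$ and $P\to S^n$. In particular $|X_0|=1$, and the geodesic tangent to $X$ projects to a geodesic in each quotient. Differentiating $u\circ\pi$ twice along it gives $\nabla^2\bar u(\bar X,\bar X)=\nabla^2u(X_0,X_0)$. With (F1), this yields
$$E_\Sigma(\bar X,\bar Y)\ \ge\ K_P(X,Y)+\nabla^2u(X_0,X_0)\,|\mu_PY|^2 . \tag{5}$$

*Case 1: $\pi(p)\in D$.* Here $g_B$ is round and $u=Az$, so $\nabla^2u=-Az\,g_B\ge\frac A2g_B$. The right side of (5) is positive by (4).

*Case 2: $\pi(p)\notin D$.* Over the open set $S^n\setminus D$, the metric $g_P$ is the product $g_B+t^2g_G$, and the star action is (3). We may choose the lift at a point $p=(y,1)$. Write $\mu_B$ for the map $\mu$ of $(S^n,g_B)$. Formula (1), with $r=t$, gives
$$X=(X_0,\,-t^{-2}\mu_BX_0),\qquad Y=(Y_0,\,-t^{-2}\mu_BY_0).$$
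Hence $X_0,Y_0$ are linearly independent, and
$$\mu_BX_0=-\mu_PX=0,\qquad \mu_BY_0=-\mu_PY .$$
Since $X=(X_0,0)$ and the metric is a product, $K_P(X,Y)=K_B(X_0,Y_0)$. The right side of (5) is thus exactly $E_B(X_0,Y_0)$, which is positive by Lemma 2.

So $(g_\Sigma,\bar u)$ is admissible. Lemma 1 now proves Theorem B, and with it Theorem A. ∎

## 6. The other homotopy 7-spheres

Theorem B also recovers the main theorem of [HLY].

**Corollary.** *Every smooth homotopy 7-sphere admits a metric of positive sectional curvature.*

*Proof.* For $k\in\mathbb Z$, let $\rho_k:S^7\to S^7$ be the $k$-th power map of the unit octonions:
$$\rho_k(v\sin\theta,\ \cos\theta)=(v\sin k\theta,\ \cos k\theta),\qquad v\in S^6 .$$
It is smooth and $G$-equivariant. The pullback
$$P_k=\{(y,Q)\in S^7\times Sp(2):\ \rho_k(y)=\pi(Q)\}$$
is therefore a star bundle, with $q\star(y,Q)=(qy,\,q\star Q)$. By Durán–Püttmann–Rigas [DPR, Theorem 1], the quotient $P_k/\star$ represents $k$ times the generator $[\Sigma_{GM}]$ of the group $\Theta_7\cong\mathbb Z/28$ of oriented homotopy 7-spheres. Apply Theorem B. ∎
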